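# Gaussian fluctuations and the almost sure Vershik–Kerov conjecture for the Plancherel measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_n$ be the Plancherel measure on Young diagrams with $n$ cells. Bufetov proved that $-n^{-1/2}\log P_n(\lambda)$ converges in probability to a constant $H$. We prove that $n^{-1/4}(-\log P_n(\lambda)-H\sqrt n)$ converges, with all moments, to a Gaussian law with an explicit positive variance. We also prove the almost sure convergence conjectured by Vershik and Kerov, in the form $-\log P_n(\lambda^{(n)})=H\sqrt n+O(n^{1/4}\sqrt{\log n})$.

## 1. Introduction

Let $\mathbb Y_n$ be the set of Young diagrams with $n$ cells. Let $P_n(\lambda)=(\dim\lambda)^2/n!$ be the Plancherel measure, with expectation $E_n$, and put
$$I_n(\lambda)=-\log P_n(\lambda)=\log n!-2\log\dim\lambda .$$

### Previous results

Vershik and Kerov [VK] showed that $I_n$ is typically of order $\sqrt n$. They conjectured that $I_n/\sqrt n$ converges to a constant along almost every infinite Young tableau, with respect to the Plancherel measure on tableaux. Bufetov [B] proved convergence in probability and in every $L^p$, $p<\infty$, and left the almost sure conjecture open. He also proved a law of large numbers for the number $h_k(\lambda)$ of cells with hook length $k$.

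Later, Mkrtchyan [M] extended Bufetov's theorem to Schur–Weyl measures. Schachinger [Sc] found a simpler expression for the limit and further terms in the expansion of the mean $E_nI_n$. Han and Xiong [HX] obtained complete expansions of the means $E_nh_k$. Aggarwal and Elboim [AE] settled the companion conjecture on the maximal dimension.

To my knowledge, the almost sure conjecture has remained open, and neither the order nor the limit law of the fluctuations of $I_n$ was known. Kerov's central limit theorem [IO] concerns polynomial observables of the diagram and does not cover $I_n$.

### New results

For $0<|t|\le\pi$ define
$$g(t)=\frac{\pi}{|t|}+\pi\sum_{m\ne0}\Big(\frac1{|t+2\pi m|}-\frac1{2\pi|m|}\Big)=\frac{\pi}{|t|}+O(t^2).$$
For a real function $f$ on $(0,\pi)$ put
$$\sigma^2(f)=\frac{16}{\pi^3}\iint_{0<s<t<\pi}\big(f(s)-f(t)\big)^2\sin^2\frac s4\,\sin\frac t2\,ds\,dt .$$
Finally, set
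$$H=\frac4{\pi^2}\int_0^\pi g(t)\sin\frac t2\,dt,\qquad \sigma^2=\sigma^2(g).$$
The integrand defining $\sigma^2(g)$ is bounded and $g$ is not constant, so $0<\sigma<\infty$.

**Theorem 1.** *Under $P_n$, the random variable $n^{-1/4}(I_n-H\sqrt n)$ converges in distribution and with all moments to $\mathcal N(0,\sigma^2)$. In particular, $\operatorname{Var}I_n\sim\sigma^2\sqrt n$.*

**Theorem 2.** *There are constants $c,C>0$ such that, for $n\ge3$ and $C\sqrt{\log n}\le x\le n^c$,*
$$P_n\big(|I_n-H\sqrt n|>xn^{1/4}\big)\le e^{-cx^2}.$$
*Consequently, for any random diagrams $\lambda^{(n)}$ with laws $P_n$, defined on one probability space,*
$$I_n(\lambda^{(n)})=H\sqrt n+O\big(n^{1/4}\sqrt{\log n}\big)\quad\text{almost surely.}$$
*In particular, the almost sure Vershik–Kerov conjecture holds.*

**Theorem 3.** *For fixed real $a_1,\dots,a_k$, the variable $n^{-1/4}\sum_ja_j(h_j-E_nh_j)$ converges in distribution and with all moments to $\mathcal N(0,\sigma^2(f))$, where $f(t)=\sum_j a_j\cos jt$. In particular, the number $h_1$ of distinct parts is asymptotically normal, with*
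$$\operatorname{Var}h_1\sim\Big(\frac{8192}{225\pi^3}-\frac{32}{3\pi^2}\Big)\sqrt n .$$

By Theorem 1, $H$ is Bufetov's constant, and the exponent $1/4$ in Theorem 2 is optimal. Numerically, $H\approx1.877$ and $\sigma\approx0.61$. For comparison, the simulations of Vershik and Pavlov [VP] give the standard deviation $0.0527\approx0.61\,n^{-1/4}$ for $I_n/\sqrt n$ at $n=18000$.

### Method

As in [VK] and [B], we write $I_n$ as a quadratic functional of the diagram plus an edge term, and use the determinantal structure found in [BOO, J]. We expand the cumulants of this functional in Fourier modes, as Aguirre, Soshnikov and Sumpter [ASS] did for pair statistics of the circular unitary ensemble. Commutator bounds for cumulants of linear statistics appear in [BD].

The main new estimate is Proposition 7. It combines a trace-norm bound and a pointwise bound on commutators to show that frequencies below $\delta$ contribute only $O(n^{1/4}\delta^{1/10})$ to the fluctuations. The proof does not use Bufetov's theorem.

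## 2. Notation and depoissonization

Throughout, $n\ge3$ and
$$\theta=\sqrt n,\qquad z=\theta e^{iu/\theta}\quad(u\in\mathbb R,\ |u|\le\pi\theta/2),\qquad y=y(t)=2\sin(t/2).$$
Thus $|z|=\theta$ and $|z-\theta|\le|u|$. The letter $C$ denotes an absolute constant, and $\Gamma$ denotes a quantity $Ce^{C|u|}$. Both may change from line to line.

We use the standard bounds for Bessel functions [W], valid for $v\in\mathbb C$ and $k\ge0$:
$$|J_0(v)|+|J_1(v)|\le \frac{Ce^{|\operatorname{Im}v|}}{(1+|v|)^{1/2}},\qquad |J_{\pm k}(v)|\le\frac{|v/2|^k}{k!}e^{|\operatorname{Im}v|}.\tag{1}$$

Let $\|F\|_p$ be the norm in $L^p(P_n)$. We write $F=O_*(a)$ if
$$\|F\|_p\le C_p\,a\quad\text{for every }p\ge1,\qquad \|F\|_p\le Cp^C a\quad\text{for every }p\ge\log n,$$
with constants independent of $n$ and of the parameters $t,\delta$ used below. Such bounds can be summed and integrated by Minkowski's inequality. Also, $F=O_*(a)$ implies $|F|^2=O_*(a^2)$.

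For a function $F$ on all diagrams, of polynomial growth in $|\lambda|$, put
$$\mathsf E_zF=e^{-z^2}\sum_{m\ge0}\frac{z^{2m}}{m!}E_mF .$$
This is an entire function of $z$. It is the integral of $F$ against a complex measure of total mass one. Cumulants under $\mathsf E_z$ are defined by the usual polynomials in the moments.

For $z=\theta$ the measure is the poissonized Plancherel measure $\mathsf P_\theta$, and Stirling's formula gives
$$P_n\le C\theta\,\mathsf P_\theta .\tag{2}$$

**Lemma 4.**

(a) *Suppose $|\mathsf E_zF_n|\le Ae^{A|u|}$ for a constant $A$, and $\mathsf E_zF_n\to\ell$ for each fixed $u$. Then $E_nF_n\to\ell$.*

(b) *Suppose that, for all $m\ge1$ and all $u$, the joint cumulants of order $m$ of $F$ and $\bar F$ under $\mathsf E_z$ have modulus at most $(2m)!(\Gamma a)^m$. Then $F=O_*(a)$.*

*Proof.* Cauchy's formula in the variable $z^2$ gives
$$E_nF=\int_{-\pi\theta/2}^{\pi\theta/2}\mathsf E_zF\;\omega_n(u)\,du,\qquad \omega_n(u)=\frac{n!}{\pi\theta}e^{z^2}z^{-2n}.$$
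Here $\int\omega_n=1$ and $|\omega_n(u)|\le Ce^{-2n\sin^2(u/\theta)}\le Ce^{-u^2/2}$. Part (a) follows by dominated convergence.

For (b), let $p$ be even. A set of size $p$ has at most $p^p$ partitions, so the moment–cumulant formula gives
$$\big|\mathsf E_z|F|^p\big|\le p^p(2p)!(\Gamma a)^p\le(4p^3\Gamma a)^p.\tag{3}$$
Integrating against $\omega_n$ gives $\|F\|_p\le C_pa$. Taking $u=0$ and using (2) gives $\|F\|_p\le Cp^3a$ for $p\ge\log n$. Other values of $p$ follow by monotonicity. ∎

## 3. Cumulants of Fourier modes

### The kernel

On $\ell^2(\mathbb Z)$, with standard basis $\mathbf e_x$, define
$$S\mathbf e_x=\mathbf e_{x+1},\qquad X\mathbf e_x=x\mathbf e_x,\qquad M_t=e^{itX},\qquad \Pi=1_{X<0},\qquad U_z=e^{z(S-S^{-1})}.$$
Then $U_z(x,x')=J_{x-x'}(2z)$. Put
$$K=K_z=U_z\Pi U_{-z},\qquad K(x,x')=\sum_{k\ge1}J_{x+k}(2z)J_{x'+k}(2z).$$
The matrix $K$ is symmetric, and $K^2=K$. Since $U_\theta$ is unitary, we have $\|U_{\pm z}\|\le e^{2|u|}$ and $\|K\|\le\Gamma$.

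Let $\eta_x(\lambda)$ be the indicator of $x\in\{\lambda_i-i:i\ge1\}$. The theorem of Borodin–Okounkov–Olshanski [BOO] and Johansson [J] states that, for distinct $x_1,\dots,x_r$,
$$\mathsf E_z\,\eta_{x_1}\cdots\eta_{x_r}=\det[K(x_i,x_j)]_{i,j=1}^r.\tag{4}$$
It is stated there for $z>0$ and extends to all complex $z$ by analyticity.

From $[X,S]=S$ and $M_tSM_{-t}=e^{it}S$ we obtain
$$U_{-z}XU_z=X+z(S+S^{-1}),\qquad U_{-z}M_tU_z=\sum_{k\in\mathbb Z}J_k(2zy)\,(ie^{it/2}S)^kM_t.\tag{5}$$
The $(0,0)$ entry of the second identity reads
$$\sum_xJ_x(2z)^2e^{itx}=J_0(2zy).\tag{6}$$

**Lemma 5.** *For $|t|\le\pi$ and $x\in\mathbb Z$:*

(a) $\|[M_t,K]\|_{\rm tr}\le\Gamma\theta|t|$, *where $\|\cdot\|_{\rm tr}$ is the trace norm;*

(b) $\|[M_t,K]\mathbf e_x\|\le\Gamma|t|^{1/5}$;

(c) $\|(K-\Pi)\mathbf e_x\|\le\Gamma(e/3)^{|x|}$ *if $|x|\ge3\theta$.*

*Proof.* Let $\phi$ be a bounded function on $\mathbb Z$ and let $A=U_z\phi(X)U_{-z}$. By (5),
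$$[X,A]=zU_z[S+S^{-1},\phi(X)]U_{-z}.$$
Comparing matrix entries gives $M_tAM_{-t}-A=i\int_0^tM_s[X,A]M_{-s}\,ds$. Therefore
$$\|[M_t,A]\|\le\Gamma\theta|t|\,\|[S+S^{-1},\phi(X)]\|,\tag{7}$$
both in operator norm and in trace norm. Since $[S+S^{-1},\Pi]$ has trace norm $2$, this proves (a).

For (b), let $L>0$. Take $\phi(k)=1$ for $k<0$ and $\phi(k)=(1-(k+1)/L)_+$ for $k\ge0$. This function is $1/L$-Lipschitz, so (7) gives $\|[M_t,A]\|\le\Gamma\theta|t|/L$.

If $L\le1$, then $A=K$. If $L>1$, we use Esseen's inequality [E]: a probability measure with characteristic function $\psi$ gives mass at most $CL\int_0^{1/L}|\psi|$ to any interval of length $L$. By (6) and (1), for every $x'$,
$$\|(\phi(X)-\Pi)U_{-\theta}\mathbf e_{x'}\|^2\le\sum_{0\le k<L}J_{x'-k}(2\theta)^2\le CL\int_0^{1/L}\frac{ds}{\sqrt{\theta s}}\le C\sqrt{L/\theta}.$$
Now $U_{-z}=U_{-\theta}U_{\theta-z}$, and $U_{\theta-z}\mathbf e_x$ has $\ell^1$ norm at most $e^{2|u|}$. Hence $\|(A-K)\mathbf e_x\|\le\Gamma(L/\theta)^{1/4}$ for all $L>0$.

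Since $\mathbf e_x$ is an eigenvector of $M_t$, every bounded operator $A'$ satisfies
$$\|[M_t,A']\mathbf e_x\|\le2\|A'\mathbf e_x\|.\tag{8}$$
Applying this to $A'=A-K$ gives
$$\|[M_t,K]\mathbf e_x\|\le\Gamma\big(\theta|t|/L+(L/\theta)^{1/4}\big).$$
The choice $L=\theta|t|^{4/5}$ proves (b).

For (c), the vector $(K-\Pi)\mathbf e_x$ equals $U_z\Pi U_{-z}\mathbf e_x$ if $x\ge0$, and $-U_z(1-\Pi)U_{-z}\mathbf e_x$ if $x<0$. Its norm is thus at most $\Gamma\sum_{k\ge|x|}|J_k(2z)|$. By (1), $|J_k(2z)|\le\Gamma(e\theta/k)^k$, which gives (c). ∎

### The modes

Define
$$N(t)=\sum_x(\eta_x-1_{x<0})e^{itx},\qquad \xi(t)=N(t)-\mathsf E_\theta N(t).$$
The sum has at most $2|\lambda|$ nonzero terms, and $\xi(-t)=\overline{\xi(t)}$. Let $T_r(t_1,\dots,t_r)$ be the joint cumulant of $\xi(t_1),\dots,\xi(t_r)$ under $\mathsf E_z$.

Since $K(x-1,x-1)-K(x,x)=J_x(2z)^2$, summation by parts and (6) give
$$\mathsf E_zN(t)=\frac{J_0(2zy)-1}{e^{it}-1}.\tag{9}$$
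Using $J_0'=-J_1$ and (1), we get
$$|T_1(t)|\le\Gamma.\tag{10}$$

For $r\ge2$, let $b_x=b_x(t_2,\dots,t_r)$ be the joint cumulant of $\eta_x,\xi(t_2),\dots,\xi(t_r)$. Then
$$T_r=\sum_xe^{it_1x}b_x,\qquad e^{it_1x}b_x=W(x,x),\qquad W=\sum(-1)^{l-1}M_{t(B_1)}K\cdots M_{t(B_l)}K.\tag{11}$$
The last sum runs over ordered set partitions $(B_1,\dots,B_l)$ of $\{1,\dots,r\}$ with $1\in B_1$, and $t(B)=\sum_{j\in B}t_j$.

This is the usual cumulant formula for determinantal processes; see [So]. Indeed, for finitely supported $\phi$, (4) gives $\mathsf E_ze^{\sum\phi(x)\eta_x}=\det(1+(e^\phi-1)K)$. Expand the logarithm and take the term multilinear in $1_{\{x\}}$ and in the functions $e^{it_j\,\cdot}1_{[-L,L]}$, $j\ge2$. As $L\to\infty$, the operators converge strongly and the cumulants converge by dominated convergence.

**Lemma 6.** *If $r\ge2$ and $|t_2|,\dots,|t_r|\le\delta\le\pi$, then*
$$\sum_x|b_x|\le r!\,\Gamma^r\theta\delta,\qquad |b_x|\le r!\,\Gamma^r\min\big(\delta^{1/5},\|(K-\Pi)\mathbf e_x\|\big).$$
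*Consequently,*
$$|T_r|\le r!\,\Gamma^r\theta\delta,\qquad \int_{-\pi}^\pi|T_r|^2\,\frac{dt_1}{2\pi}\le(r!\,\Gamma^r)^2\,\theta\delta^{6/5}.\tag{12}$$

*Proof.* Since $b_x$ does not depend on $t_1$, take $t_1=0$. The sum defining $W$ has at most $2^rr!$ terms. Its signs add up to zero, as one sees by taking $K=1$, for which the process is deterministic.

In each term, move all factors $M_{t_j}$ to the left and use $K^2=K$. The result is $M_{t_2+\dots+t_r}K$, plus at most $r^2$ products that each contain a commutator $[M_{t_j},K]$. The main terms cancel in the sum. By Lemma 5(a),
$$\sum_x|b_x|\le\|W\|_{\rm tr}\le r!\,\Gamma^r\theta\delta .$$

Next, apply each term of $W$ to $\mathbf e_x$. Work from right to left, using $K^2=K$ and
$$M_tK\mathbf e_x=e^{itx}K\mathbf e_x+[M_t,K]\mathbf e_x.$$
Each product gives $e^{i(t_2+\dots+t_r)x}K\mathbf e_x$, with an error of norm at most $r\Gamma^r\max_j\|[M_{t_j},K]\mathbf e_x\|$. The main terms cancel again. The pointwise bounds now follow from Lemma 5(b) and from (8) with $A'=K-\Pi$.

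Finally, (12) follows from (11) and Parseval's identity. ∎

By (10), (12) and Lemma 4(b),
$$\xi(t)=O_*\big((1+\theta|t|)^{1/2}\big),\qquad |t|\le\pi.\tag{13}$$

We need two more facts about $T_2$. First,
$$T_2(s,t)=\sum_{x,x'}V(x,x')e^{isx+itx'},\qquad V(x,x')=K(x,x)1_{x=x'}-K(x,x')^2.\tag{14}$$
The rows and columns of $V$ have $\ell^1$ norm at most $\|K\|+\|K\|^2$. Hence $V$ has operator norm at most $\Gamma$, and so does the operator on $L^2(dt/2\pi)$ with kernel $T_2$. Since $V$ vanishes when $K$ is replaced by $\Pi$, we also have $\|V\mathbf e_x\|_{\ell^1}\le\Gamma\|(K-\Pi)\mathbf e_x\|$.

Second, for real $z$, formula (11) says that $T_2(t,-t)$ is the squared Hilbert–Schmidt norm of $(1-K)M_{-t}K$. By (5) and analytic continuation,
$$T_2(t,-t)=\Phi(2zy),\qquad \Phi(v)=\sum_{k\ge1}kJ_k(v)^2 .$$
The recurrences $2J_k'=J_{k-1}-J_{k+1}$ and $2kJ_k=v(J_{k-1}+J_{k+1})$ give, by telescoping,
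$$\Phi'(v)=\tfrac v2\big(J_0(v)^2+J_1(v)^2\big).$$
From (1) and the large-argument asymptotics of $J_0$ and $J_1$ we obtain
$$|\Phi(2zy)-\Phi(2\theta y)|\le\Gamma,\qquad \Phi(v)=\frac{|v|}\pi+O\big(\log(1+|v|)\big)\quad(v\in\mathbb R).\tag{15}$$

## 4. Quadratic statistics

For a real, even, measurable function $f$ on $[-\pi,\pi]$ put
$$Q(f)=\int_{-\pi}^\pi f(t)\big(|\xi(t)|^2-\Phi(2\theta y)\big)\frac{dt}{2\pi}.$$
Then $\mathsf E_\theta Q(f)=0$. Let $\kappa_m(f)$ be the $m$-th cumulant of $Q(f)$ under $\mathsf E_z$.

**Proposition 7.**

(a) *If $1/\theta\le\delta\le\pi$ and $|f|\le\delta^{-1}1_{[-\delta,\delta]}$, then for all $m\ge1$,*
$$|\kappa_m(f)|\le(2m)!\,\big(\Gamma\theta^{1/2}\delta^{1/10}\big)^m .$$

(b) *If $|f|\le1$, then $|\kappa_m(f)|\le(2m)!\,(\Gamma\theta^{2/5})^m$ for all $m\ne2$.*

*Proof.* In both cases the measure $|f|\,dt/2\pi$ has mass at most one. By (10) and (15), $|\kappa_1(f)|\le\Gamma$. So assume $m\ge2$.

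Associate a multigraph with each set partition $\mathcal P$ of $\{1,\dots,m\}\times\{+,-\}$. Its vertices are the blocks, and edge $j$ joins the blocks containing $(j,+)$ and $(j,-)$. Thus a block $B$ has degree $|B|$. The Leonov–Shiryaev formula for cumulants of products [LS], which is an algebraic identity, gives
$$\kappa_m(f)=\sum_{\mathcal P\text{ connected}}\int\prod_{B\in\mathcal P}T_{|B|}\big((\pm t_j)_{(j,\pm)\in B}\big)\prod_{j=1}^mf(t_j)\frac{dt_j}{2\pi}.\tag{16}$$
Cutting permutations of $2m$ symbols into segments shows that
$$\sum_{\mathcal P}\prod_{B\in\mathcal P}|B|!\le4^m(2m)!.$$
It therefore suffices to bound each integral by $\Gamma^m\prod_B|B|!$ times the asserted powers of $\theta$ and $\delta$.

(a) Put $a=\theta^{1/2}\delta^{1/10}\ge1$. By (12), the graph with one vertex contributes at most $(2m)!\,\Gamma^{2m}\theta\delta$. This is enough, because $\theta\delta\le\pi a^2\le\pi a^m$.

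Now consider a graph with at least two vertices. Attach to each half-edge $(j,\pm)$ the factor $\sqrt{f(t_j)}$, for a fixed choice of complex square root. At each vertex, integrate out the variables of its loops. The integral becomes $\int\prod_BF_B$, where each remaining variable occurs in exactly two of the functions $F_B$. Applying the Cauchy–Schwarz inequality to one variable at a time gives
$$\Big|\int\prod_BF_B\Big|\le\prod_B\|F_B\|_{L^2}.\tag{17}$$

By connectedness, every vertex has an edge that is not a loop. Let $B$ have degree $r\ge2$, and apply the second bound of (12) in the variable of such an edge. All other variables, including the loop variables, are integrated against a measure of mass at most one on $[-\delta,\delta]$. Hence
$$\|F_B\|_{L^2}\le r!\,\Gamma^r\big(\delta^{-1}\theta\delta^{6/5}\big)^{1/2}=r!\,\Gamma^ra.$$
For degree one, $\|F_B\|_{L^2}\le\Gamma$ by (10). The degrees add up to $2m$, so at most $m$ vertices have degree at least two. This proves (a).

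(b) Let $m\ge3$. The one-vertex graph contributes a factor $\theta\le\theta^{2m/5}$. For the other graphs, use the same construction with $\delta=\pi$. Each vertex of degree at least two then costs a factor $\theta^{1/2}$ in (17). We reduce their number before applying (17).

For a vertex of degree two, $F_B$ is the kernel of an operator of norm at most $\Gamma$, by the remark after (14). If its two neighbours are distinct, integrate over one of its edges, merging it into that neighbour. This creates no loop and preserves the remaining degrees. It multiplies the neighbour's $L^2$ norm by at most the operator norm of $F_B$. The same holds for the neighbour's operator norm if it has degree two.

Repeat this as long as possible. The total cost is at most a factor $\Gamma$ per removed vertex. At the end, every vertex of degree two is joined by a double edge to a single neighbour.

If such a neighbour has degree two, the graph has only two vertices, and $2\le4m/5$. Otherwise, group each vertex of degree $r\ge3$ with the $j\le\lfloor r/2\rfloor$ vertices of degree two attached to it. The group has total degree $r+2j$, and
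$$1+j\le\tfrac25(r+2j).$$
In either case at most $4m/5$ vertices of degree at least two remain. Now (17) proves (b). ∎

## 5. The Gaussian limit for bounded weights

**Proposition 8.** *Let $f$ be a fixed bounded, real, even function. Under $P_n$, all moments of $\theta^{-1/2}Q(f)$ converge to those of $\mathcal N(0,\sigma^2(f))$.*

*Proof.* It suffices to prove that, for each fixed $u$,
$$\kappa_2(f)/\theta\to\sigma^2(f).\tag{18}$$
Indeed, all other cumulants of $\theta^{-1/2}Q(f)$ under $\mathsf E_z$ tend to zero by Proposition 7(b). Proposition 7(a) with $\delta=\pi$ then supplies the domination needed to apply Lemma 4(a) to each moment.

For $m=2$, a graph in (16) with a vertex of degree one has exactly one vertex of higher degree, so it contributes $O(\theta^{1/2})$. Since $f$ is even,
$$\kappa_2(f)=\iint f(s)f(t)\big[2T_2(s,t)T_2(-s,-t)+T_4(s,-s,t,-t)\big]\frac{ds\,dt}{4\pi^2}+O(\theta^{1/2}).\tag{19}$$

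**Local limit of the kernel.** We use the spectral argument of [BO]. Suppose $x/\theta\to a\in\mathbb R$. By (5), $S^{-x}K_\theta S^x$ is the spectral projection onto $(-\infty,0)$ of
$$(X+x)/\theta-S-S^{-1}.$$
On finitely supported vectors, these operators converge to the bounded operator $a-S-S^{-1}$, which has no eigenvalues. Hence the projections converge strongly to its spectral projection $K^a$ onto $(-\infty,0)$; see [K, Ch. VIII, §1].

The operators $U_{\pm(z-\theta)}$ commute with $S$ and $K^a$, and converge in norm. Therefore $S^{-x}K_zS^x\to K^a$ strongly as well.

For $|a|\ge2$, $K^a$ is $0$ or $1$. For $|a|<2$, write
$$a=2\cos(\alpha/2),\qquad 0<\alpha<2\pi,\qquad |da|=\sin(\alpha/2)\,d\alpha .$$
After Fourier transform, $K^a$ is multiplication by the indicator $\chi$ of an arc of length $\alpha$, and $M_t$ is a rotation of the circle.

**The first term in (19).** By (14), this term equals $2\operatorname{tr}(A_fVA_fV)$, where $A_f$ is the convolution operator with symbol $f$. The operators $S^{-x}VS^x$ are uniformly bounded and their columns converge in $\ell^1$. They thus converge strongly, and for $|a|<2$ the limit is the convolution operator with symbol
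$$\int\chi(\varphi)\big(1-\chi(\varphi+t)\big)\frac{d\varphi}{2\pi}=\frac{\min(|t|,\alpha,2\pi-\alpha)}{2\pi}.$$
For $|a|\ge2$ the limit is zero.

The diagonal entries of $A_fVA_fV$ are bounded. Those with $|x|\ge3\theta$ have sum $o(1)$, by Lemma 5(c) and the bound on $V\mathbf e_x$ after (14). By bounded convergence in $a=x/\theta$, the first term divided by $\theta$ tends to
$$\frac1{2\pi^3}\int_0^\pi f(t)^2w(t)\,dt,\tag{20}$$
where
$$w(t)=\int_0^{2\pi}\min(t,\alpha,2\pi-\alpha)^2\sin\frac\alpha2\,d\alpha=16t\sin\frac t2+32\cos\frac t2-32 .$$

**The second term in (19).** We have $T_4(s,-s,t,-t)=\sum_xW(x,x)$. The four frequencies add up to zero, so $S^{-x}WS^x$ is given by (11) with $S^{-x}KS^x$ in place of $K$. By Lemmas 5(c) and 6,
$$\theta^{-1}T_4(s,-s,t,-t)\to\int_{-2}^2\tau_a(s,t)\,da$$
boundedly in $s,t$. Here $\tau_a$ is the entry $W(0,0)$ computed with $K^a$.

Write $\langle v_1,\dots,v_k\rangle=\int\prod_j\chi(\varphi+v_j)\,d\varphi/2\pi$. Each product in (11) contributes the bracket of the partial sums of $t(B_1),\dots,t(B_l)$. Let $\Sigma$ be the sum of the brackets of the four triples chosen from $0,s,t,s+t$. The terms with $l=1,2,3,4$ contribute, respectively,
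$$\begin{aligned}
&\langle0\rangle,\\
&-\langle0\rangle-2\langle0,s\rangle-2\langle0,t\rangle-\langle0,s+t\rangle-\langle s,t\rangle,\\
&2\langle0,s\rangle+2\langle0,t\rangle+2\Sigma,\\
&-\Sigma-2\langle0,s,t,s+t\rangle .
\end{aligned}$$
Adding these and using inclusion–exclusion gives
$$\tau_a(s,t)=-\frac1{2\pi}\operatorname{Leb}\{\varphi:\chi(\varphi)=\chi(\varphi+s+t)\ne\chi(\varphi+s)=\chi(\varphi+t)\}.$$

Let $0<s<t<\pi$. The condition says that one endpoint of the arc lies in $(\varphi,\varphi+s)$ and the other lies in $(\varphi+t,\varphi+t+s)$. The set therefore has measure
$$(s-|t-\alpha|)_++(s-|t-(2\pi-\alpha)|)_+ .$$
Its integral against $\sin(\alpha/2)\,d\alpha$ is
$$\mu(s,t)=2\sin\frac t2\int_{-s}^s(s-|v|)\cos\frac v2\,dv=32\sin^2\frac s4\,\sin\frac t2 .$$
Extend $\mu$ symmetrically to $[0,\pi]^2$. Since $T_4(s,-s,t,-t)$ is symmetric and even in each of $s,t$, the second term of (19) divided by $\theta$ tends to
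$$-\frac1{2\pi^3}\int_0^\pi\!\!\int_0^\pi f(s)f(t)\mu(s,t)\,ds\,dt.\tag{21}$$

Finally,
$$\int_0^\pi\mu(s,t)\,ds=16\sin\tfrac t2\,\big(t-2\sin\tfrac t2\big)+32\big(1-\cos\tfrac t2\big)\cos\tfrac t2=w(t).$$
So (20) and (21) add up to
$$\frac1{2\pi^3}\iint_{0<s<t<\pi}(f(s)-f(t))^2\mu(s,t)\,ds\,dt=\sigma^2(f).$$
This proves (18). ∎

## 6. Reduction of $I_n$ to a quadratic statistic

### An exact decomposition

For a cell $\square=(i,j)$, let $c_\square=j-i$ be its content and $h_\square$ its hook length. Put $R(t)=\sum_{\square\in\lambda}e^{itc_\square}$. Summing along rows gives $N(t)=(1-e^{-it})R(t)$. We use the known identity
$$2\sum_\square\cos(h_\square t)=2\operatorname{Re}R(t)-y^2|R(t)|^2 .\tag{22}$$

To check it, put $\zeta_x=\eta_x-1_{x<0}$, so that $\sum_x\zeta_x=0$. Cells of hook length $k\ge1$ correspond to sites $x$ with $\eta_x=0$ and $\eta_{x+k}=1$. Hence
$$h_k=\sum_x\eta_{x+k}(1-\eta_x)=\sum_{x\ge k}\zeta_x-\sum_{x<-k}\zeta_x-\sum_x\zeta_{x+k}\zeta_x .$$
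The three terms are the coefficients of $e^{ikt}$ in $R$, $\bar R$ and $-|N|^2$. Both sides of (22) are even trigonometric polynomials that agree at $t=0$, so (22) follows.

By (9), $\mathsf E_\theta R=(1-J_0(2\theta y))/y^2$. Let $D=R-\mathsf E_\theta R$, so that $|\xi|=|yD|$. Then (22) becomes
$$2\sum_\square\cos(h_\square t)=\frac{1-J_0(2\theta y)^2}{y^2}+2J_0(2\theta y)\operatorname{Re}D(t)-|\xi(t)|^2 .\tag{23}$$
On $\mathbb Y_n$ we have $D(0)=0$ and $|D|\le2n$. Together with (13), this gives
$$\xi(t)=O_*\big(\min\{n|t|,(1+\theta|t|)^{1/2}\}\big),\qquad|t|\le\pi.\tag{24}$$

For each integer $k\ge1$, unfolding the sum that defines $g$ gives
$$\int_{-\pi}^\pi g(t)(1-\cos kt)\frac{dt}{2\pi}=\lim_{L\to\infty}\Big(\int_0^{(2L+1)\pi}\frac{1-\cos kt}t\,dt-\sum_{m=1}^L\frac1m\Big)=\log(2\pi k).$$
The hook formula says that $I_n=2\sum_\square\log h_\square-\log n!$. Combining these two facts with (23), we obtain on $\mathbb Y_n$
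$$I_n=d_n+Q(g)-2\Lambda,\tag{25}$$
where
$$\Lambda=\frac1\pi\int_0^\pi g(t)J_0(2\theta y)\operatorname{Re}D(t)\,dt$$
and
$$d_n=\frac1\pi\int_0^\pi g(t)\Big(2n+\frac{J_0(2\theta y)^2-1}{y^2}+\Phi(2\theta y)\Big)dt-2n\log2\pi-\log n!\,.$$
We treat the three terms of (25) in turn.

### Low frequencies

Put $g_\delta=g\,1_{|t|>\delta}$.

**Lemma 9.** *For $1/\theta\le\delta\le\pi$, we have $Q(g-g_\delta)=O_*(\theta^{1/2}\delta^{1/10})$. In particular, $Q(g)=O_*(\theta^{1/2})$.*

*Proof.* Consider the shells $2^{-j-1}\delta<|t|\le2^{-j}\delta$ with $j\ge0$ and $2^{-j}\delta\ge1/\theta$. Since $|g(t)|\le C/|t|$, Proposition 7(a) and Lemma 4(b) show that shell $j$ contributes $O_*(\theta^{1/2}(2^{-j}\delta)^{1/10})$. These bounds form a geometric series.

The remaining region lies in $|t|\le1/\theta$. By (24) and (15), it contributes $O_*(\log n)$. This is enough, since $\theta^{1/2}\delta^{1/10}\ge\theta^{2/5}$. ∎

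### The linear term

**Lemma 10.** $\Lambda=O_*(\theta^{2/5})$.

*Proof.* We compare $\Lambda$ with
$$\Lambda_0=\int_0^\infty J_0(2\theta t)\operatorname{Re}D(t)\,\frac{dt}t .$$
For $0<t\le\pi$ we have $2t/\pi\le y\le t$ and $t-y\le Ct^3$. So (1) gives
$$|J_0(2\theta y)-J_0(2\theta t)|\le C(1+\theta t)^{-1/2}\min(1,\theta t^3).$$
The function $g(t)/\pi-1/t$ is bounded. Since $\operatorname{Re}D$ is even and $2\pi$-periodic, the part $t>\pi$ of $\Lambda_0$ folds back to $[0,\pi]$ with a weight $O(\theta^{-1/2})$. Hence
$$|\Lambda-\Lambda_0|\le C\int_0^\pi\frac{1+\min(1/t,\theta t^2)}{(1+\theta t)^{1/2}}\,\frac{|\xi(t)|}t\,dt .$$
By (24), it follows that
$$\Lambda-\Lambda_0=O_*\Big(\int_0^\pi\big[\min(n,t^{-1})+\min(t^{-2},\theta t)\big]dt\Big)=O_*(\theta^{1/3}).$$

The integrated form of Weber's discontinuous integral [W, §13.42] states that, for real $v$,
$$\int_0^\infty J_0(2\theta t)\frac{1-\cos vt}t\,dt=\operatorname{arccosh}\max\Big(1,\frac{|v|}{2\theta}\Big).$$
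On $\mathbb Y_n$ we have $|\lambda|=\mathsf E_\theta|\lambda|$, and therefore
$$\Lambda_0=\mathsf E_\theta G-G,\qquad G=\sum_{\square:\,|c_\square|>2\theta}\operatorname{arccosh}\frac{|c_\square|}{2\theta}.$$
Let $\rho=(\max(\lambda_1,\lambda_1')-2\theta)_+$, where $\lambda'$ is the transpose of $\lambda$. The sum $G$ has at most $2\rho^2$ terms, each at most $\sqrt{\rho/\theta}$. Thus $0\le G\le2\rho^{5/2}\theta^{-1/2}$.

Cauchy's estimate for the generating function of the Bessel functions gives $|J_k(2\theta)|\le e^{2\theta\sinh s-ks}$ for $s>0$. With $s=\theta^{-1/3}$ this becomes
$$|J_k(2\theta)|\le Ce^{-(k-2\theta)\theta^{-1/3}}.$$
Since $\eta_{\lambda_1-1}=1$ and $\mathsf P_\theta$ is invariant under transposition, for $r\ge0$ we get
$$\mathsf P_\theta(\rho>r\theta^{1/3})\le2\sum_{x>2\theta+r\theta^{1/3}-1}K_\theta(x,x)\le C\theta^{2/3}e^{-2r}.$$
By (2), the $L^p$ norm of $\rho$ is at most $C\theta^{1/3}(p+\log n)$ under both $\mathsf P_\theta$ and $P_n$. Hence $\Lambda_0=O_*(\theta^{1/3}\log^{5/2}n)$, which proves the lemma. ∎

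### The constant term

**Lemma 11.** $d_n=H\theta+O(\log^2n)$.

*Proof.* By (15),
$$\frac1\pi\int_0^\pi g(t)\Phi(2\theta y)\,dt=H\theta+O(\log^2n).$$

Put $\Psi(v)=J_0(v)^2-1+v^2/2$, which is $O(v^4)$ near zero. Under the substitution $y=2\sin(t/2)$,
$$\frac1\pi g(t)\,dt=\big(1+y^2q(y)\big)\frac{dy}y,$$
where $q$ is integrable on $(0,2)$ and bounded near zero. The rest of the integral in $d_n$ therefore equals
$$4\theta^2\int_0^{4\theta}\frac{\Psi(v)}{v^3}\,dv+\int_0^2\Psi(2\theta y)\,q(y)\frac{dy}y .$$
Use $|J_0(v)^2-1|\le\min(1,v^2)$ for real $v$. The first summand is $n\log n+\beta_1n+O(1)$ and the second is $\beta_2n+O(\log n)$, for some constants $\beta_1,\beta_2$. By Stirling's formula,
$$d_n=\beta n+H\theta+O(\log^2n)$$
for some constant $\beta$.

By (25) and Lemmas 9 and 10, $E_nI_n=d_n+O(\theta^{1/2})$. But $E_nI_n$ is the entropy of $P_n$, so $0\le E_nI_n\le\log|\mathbb Y_n|=O(\sqrt n)$. Hence $\beta=0$. ∎

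## 7. Proofs of the theorems

Formula (25) and Lemmas 9–11 give, uniformly for $1/\theta\le\delta\le\pi$,
$$I_n-H\theta=Q(g_\delta)+O_*\big(\theta^{1/2}\delta^{1/10}\big).\tag{26}$$

**Proof of Theorem 1.** Fix $\delta>0$. By Proposition 8, the moments of $\theta^{-1/2}Q(g_\delta)$ converge to those of $\mathcal N(0,\sigma^2(g_\delta))$. For $s<t$ we have $|g_\delta(s)-g_\delta(t)|\le C/s$. So $\sigma^2(g_\delta)\to\sigma^2$ as $\delta\to0$, by bounded convergence.

By (26), for large $n$ the variable $\theta^{-1/2}(I_n-H\theta)$ is within $C_p\delta^{1/10}$ of $\theta^{-1/2}Q(g_\delta)$ in $L^p(P_n)$. Letting $n\to\infty$ and then $\delta\to0$ proves convergence of every moment. The Gaussian law is determined by its moments, so convergence in distribution follows. ∎

**Proof of Theorem 2.** Take $\delta=\theta^{-1/20}$ and $Y=Q(g_\delta)$, and work first under $\mathsf P_\theta$. Split $g_\delta$ into dyadic shells and apply Proposition 7(a) with $m=2$ and $u=0$. The triangle inequality in $L^2(\mathsf P_\theta)$ gives $\kappa_2(g_\delta)\le C\theta$. Since $|g_\delta|\le C\theta^{1/20}$, Proposition 7(b) gives
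$$|\kappa_m(g_\delta)|\le(2m)!\,(C\theta^{9/20})^m\qquad(m\ne2).$$

Let $p$ be even. In the moment–cumulant formula, separate the blocks of size two and bound the remaining blocks as in (3). This gives
$$\mathsf E_\theta Y^p\le\sum_{k=0}^{p/2}\binom p{2k}(2k-1)!!\,(C\theta)^k\big(Cp^3\theta^{9/20}\big)^{p-2k}\le\big(C\sqrt{p\theta}+Cp^3\theta^{9/20}\big)^p .$$
By (2) and (26), for even $p\ge\log n$,
$$\big\|\theta^{-1/2}(I_n-H\theta)\big\|_p\le C\sqrt p+Cp^C\theta^{-1/200}.$$
The right side is at most $C_0\sqrt p$ when $p\le n^{2c}$, for suitable absolute constants $C_0\ge1$ and $c>0$.

Given $x$ in the stated range, let $p$ be the largest even integer not exceeding $(x/(eC_0))^2$. If the constant $C$ in the theorem is large enough, then $\log n\le p\le n^{2c}$. Markov's inequality bounds the probability in the theorem by $(C_0\sqrt p/x)^p\le e^{-p}$. After decreasing $c$ if necessary, this is the asserted tail bound.

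Now take $x=C'\sqrt{\log n}$ with $C'$ large. The resulting probabilities are summable in $n$, and the first Borel–Cantelli lemma gives the almost sure statement for any coupling. Under the Plancherel measure on infinite tableaux, the $n$-th diagram has law $P_n$. The conjecture of Vershik and Kerov is therefore a special case. ∎

**Proof of Theorem 3.** Multiply (23) by $f(t)=\sum_ja_j\cos jt$ and integrate. With a deterministic number $d_n'$, we get
$$\sum_ja_jh_j=d'_n-Q(f)+2\int_{-\pi}^\pi f(t)J_0(2\theta y)\operatorname{Re}D(t)\,\frac{dt}{2\pi}.$$
By (1) and (24), the last term is $O(\log n)$ in every $L^p(P_n)$. Proposition 8, which also gives $E_nQ(f)=o(\theta^{1/2})$, now yields the limit.

For $f(t)=\cos t$, integrating first in $t$ gives
$$\sigma^2(f)=\frac{16}{\pi^3}\cdot\frac{64}{15}\int_0^\pi\sin^2\frac s4\,\cos^5\frac s2\,ds=\frac{8192}{225\pi^3}-\frac{32}{3\pi^2}.\qquad∎$$
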